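\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Con}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Dispersion in the Einstein--Euler model]{Global radial solutions without collapse\\ in the Einstein--Euler model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a spherically symmetric, self-gravitating relativistic fluid with a linear pressure law and any sound speed strictly between zero and the speed of light. Below an explicit scale-invariant threshold, asymptotically flat data are shown to generate global entropy solutions which contain no trapped spheres and whose metric converges uniformly to the Minkowski one. Shocks, vacuum and the centre of symmetry are included.
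\end{abstract}

\maketitle

\section{Einstein--Euler model of a self-gravitating fluid}

\subsection*{Formulation of the problem}
This paper concerns the Einstein equations for a perfect fluid with energy density $\rho\ge0$ and pressure $c^2\rho$. The speed of light and the gravitational constant equal $1$, and the sound speed $c\in(0,1)$ is fixed. Radiation corresponds to $c^2=1/3$. A spherically symmetric metric is written as
$$
g=-a^2\dd t^2+N^{-2}\dd r^2+r^2\dd\Omega^2,\qquad N=\sqrt{1-2\mu},\qquad \mu=\frac{m(t,r)}{r},
$$
where $m$ is the Hawking mass and $t$ is the proper time at the centre. Trapped spheres cannot occur while $\mu<1/2$.

Let $\tanh\psi$ be the radial velocity of the fluid. We put $\varrho=4\pi r^2\rho$ and
\begin{gather*}
E=\varrho(\cosh^2\psi+c^2\sinh^2\psi),\qquad P=\varrho(\sinh^2\psi+c^2\cosh^2\psi),\\
S=(1+c^2)\varrho\cosh\psi\sinh\psi .
\end{gather*}
The map $(\varrho,\psi)\mapsto U=(E,S)$ is a diffeomorphism of $(0,\infty)\times\R$ onto the cone $\K=\{|S|<E\}$, and $U=0$ represents vacuum. With $F(U)=(S,P)$ and $q=aN$, the Cauchy problem takes the form
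\begin{gather}
U_t+(qF(U))_r=\frac qr\,(0,G),\qquad U(0,r)=U_0(r),\qquad r>0,\ t>0,\label{eq}\\
m(t,r)=\int_0^rE\dd r',\qquad \log q(t,r)=\int_0^r\Gamma\,\frac{\dd r'}{r'},\label{met}
\end{gather}
where
\begin{equation}\label{GG}
\Gamma=\frac{2\mu-(1-c^2)\varrho}{N^2},\qquad G=2c^2\varrho-\frac{2c^2\varrho^2+(1-c^2)\mu\varrho}{N^2}.
\end{equation}
This standard reduction (cf. \cite{GT}) is recalled in Appendix \ref{app}. Asymptotically flat data have finite total mass $M=\int_0^\infty E_0\dd r$.

Problem \eqref{eq}--\eqref{met} is invariant under the scaling $\rho(t,r)\mapsto\lambda^2\rho(\lambda t,\lambda r)$. It has the scale-invariant singular steady state (see \cite{MZ})
\begin{equation}\label{sing}
\psi=0,\qquad 4\pi r^2\rho=\mu=\mu_s\equiv\frac{2c^2}{1+6c^2+c^4},
\end{equation}
which gives a natural unit for the size of initial data.

\subsection*{Small data for other kinds of matter}
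Small perturbations of the Minkowski spacetime disperse in vacuum \cite{CK}. In spherical symmetry, the same was proved by Christodoulou for a massless scalar field \cite{C86}, later under a scale-invariant smallness condition \cite{C93}, and by Rein and Rendall for collisionless matter \cite{RR}. For dust, which is the case $c=0$, dispersion fails: a homogeneous ball at rest collapses however dilute it is \cite{OS}.

\subsection*{Fluids and shock waves}
For $0<c<1$, smallness does not prevent shocks, cf. \cite{C07,RS}, so a general theory has to deal with weak solutions. Groah and Temple \cite{GT} constructed spherically symmetric solutions of bounded variation, locally in time and away from the centre. Burtscher and LeFloch \cite{BL} continued a class of such solutions until trapped surfaces appear. Naked singularities can form from smooth data if $c$ is small \cite{GHJ}. Global results for the coupled system are available in cosmological settings, either with shocks and a torus symmetry \cite{LR,LL} or when expansion suppresses the shocks \cite{RSp}.

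Without gravity and in one space dimension, global weak solutions were obtained in \cite{ST,LY}. For Newtonian gravity, the radial theory in \cite{CHWY} covers the pressure $\rho^\gamma$ with $\gamma>6/5$, under a restriction on the mass if $\gamma\le4/3$. It relies on the energy, which is supercritical for a linear pressure law.

\subsection*{Outline of the results}
The results above leave a basic question open: \emph{does a small, isolated, spherically symmetric body of perfect fluid disperse, or can converging waves and shocks drive it to collapse?} We are not aware of a published result which excludes collapse for general small data. Theorem \ref{main} and Corollary \ref{flat} give dispersing solutions for every $c\in(0,1)$. The data are merely bounded and measurable. Smallness is imposed on one scale-invariant quantity, with an explicit constant, while the mass and the maximum of the density are arbitrary.

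The main step is a maximum principle for a pair of quantities: the Hawking mass, and the incoming Riemann invariant corrected by a power of $N$. Each of them prevents the other from reaching a barrier. Invariant regions for viscous conservation laws go back to \cite{CCS}, and radius-dependent bounds on Riemann invariants were used in \cite{Ts,HLY}. The first-contact argument for the enclosed mass, with a barrier equal to the minimum of a critical and a subcritical profile, is a technique from the work \cite{BKP} on the Keller--Segel system.

The outgoing Riemann invariant is controlled only in an integral sense. We therefore prove a compactness lemma for unbounded states with vacuum, within the framework of Tartar, Murat and DiPerna \cite{Ta,Mu,DiP}. Exponential entropies and analytic continuation in their parameter were used for the Newtonian isothermal gas by Huang and Wang \cite{HW}; see also \cite{LS,LY}.

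\subsection*{Notation}
Throughout,
\begin{equation}\label{const}
b=c+\frac1c>2,\qquad \delta_*=\frac{2c(1-c)}{1+c}<1,\qquad \mu_*=\frac{c^2(1-c)}{1+c+3c^2-c^3},
\end{equation}
so that $2b\mu_*/(1-2\mu_*)=\delta_*$. The Riemann invariants are used in two forms,
$$
\Phi_\pm=\varrho\, e^{\pm b\psi},\qquad W=\tfrac1b\log\Phi_+,\qquad Z=\tfrac1b\log\Phi_-,
$$
with $\Phi_\pm=0$ in vacuum. Note that
\begin{equation}\label{EPhi}
\varrho\le E\le\varrho\, e^{2|\psi|}\le\max\{\Phi_+,\Phi_-\}.
\end{equation}
The \emph{concentration} of a state $U=U(r)$ is the scale-invariant number
\begin{equation}\label{conc}
\Con(U)=\operatorname*{ess\,sup}_{r>0}\ \max\big\{\mu,\ \Phi_-N^{-b}\big\},
\end{equation}
understood as $\infty$ if $\sup\mu\ge1/2$. For vectors in $\R^2$ we write $X\wedge Y=X^0Y^1-X^1Y^0$.

\section{Statement of the results}

By a \emph{global entropy solution} we mean a function $U\in L^2_{\rm loc}([0,\infty)^2)$ with values in $\K\cup\{0\}$ which has the following properties. The functions defined by \eqref{met} satisfy $\sup\mu<1/2$ and $\log q\in L^\infty$. The identity
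\begin{equation}\label{weak}
\iint\Big(U\cdot\varphi_t+qF(U)\cdot\varphi_r+\frac qr\,G\varphi_2\Big)\dd r\dd t+\int U_0\cdot\varphi(0,r)\dd r=0
\end{equation}
holds for all $\varphi=(\varphi_1,\varphi_2)\in C^1_c([0,\infty)^2)$ with $\varphi_2(t,0)=0$. Finally, the second law of thermodynamics
\begin{equation}\label{second}
\p_t\big(N^{-1}r^2\rho^{\frac1{1+c^2}}\cosh\psi\big)+\p_r\big(a\,r^2\rho^{\frac1{1+c^2}}\sinh\psi\big)\ge0
\end{equation}
holds in the sense of distributions for $t,r>0$. The test functions in \eqref{weak} correspond to functions and radial vector fields on $\R^3$, so the equations hold across the centre.

\begin{theorem}[Global solutions without collapse]\label{main}
Let $0<c<1$. Assume that $\rho_0\ge0$ and $\psi_0$ are bounded measurable functions, that $M<\infty$, and that
\begin{equation}\label{small}
\Con(U_0)<\mu_*.
\end{equation}
Then problem \eqref{eq}--\eqref{met} has a global entropy solution such that $m(t,\infty)=M$ and
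\begin{equation}\label{nocol}
\Con(U(t))\le\Con(U_0)\qquad\text{for a.e. } t>0.
\end{equation}
In particular, $2m/r<2\mu_*<1$ everywhere. For each $\delta\in(0,\delta_*)$ there is a constant $C$ such that
\begin{equation}\label{decay}
\mu(t,r)+\Phi_-(t,r)\le C\Big(\frac r{1+t}\Big)^{\delta}\qquad\text{for a.e. } t,r>0.
\end{equation}
Moreover, $E\in L^\infty\big((0,T);L^p(0,R)\big)$ for all finite $T$, $R$ and $p\ge1$.
\end{theorem}

The proof is organized as follows. Section \ref{sec:ent} collects algebraic properties of the system. In Section \ref{sec:loc} we solve a parabolic approximation locally in time. Proposition \ref{barrier} keeps its solutions below suitable barriers, and Proposition \ref{moments} supplies integrability. The limit is taken in Section \ref{sec:lim}.

\begin{remark}
By \eqref{EPhi}, condition \eqref{small} is satisfied whenever
$$
\operatorname*{ess\,sup}_{r>0}\,4\pi r^2\rho_0(r)\,e^{b|\psi_0(r)|}<\mu_*(1-2\mu_*)^{b/2}.
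$$
For radiation, $\mu_*\approx0.059$ and $\mu_s=3/14$. In this case the theorem applies to all bounded data at rest with finite mass and $4\pi r^2\rho_0\le0.05$. As $c\to0$, we have $\mu_*/\mu_s\to1/2$. We do not claim that $\mu_*$ is optimal.
\end{remark}

\begin{remark}
Converging shocks may make the density unbounded at the centre, and the theorem allows this. Estimate \eqref{decay} shows that any such singularity is weaker, in the mean, than that of \eqref{sing}, because $m/r\to0$ as $r\to0$. Uniqueness of entropy solutions is not addressed here.
\end{remark}

The gravitational field of these solutions decays uniformly in space.

\begin{corollary}[Convergence to the Minkowski metric]\label{flat}
For each $\delta\in(0,\delta_*)$, the solution in Theorem \ref{main} satisfies
$$
\sup_{r>0}\big(|a(t,r)-1|+|N(t,r)-1|\big)\le C(1+t)^{-\frac{\delta}{1+\delta}}\qquad\text{for a.e. } t>0.
$$
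\end{corollary}

\begin{remark}
The coefficients $a$ and $N$ are bounded above and below by positive constants on the whole of $[0,\infty)\times\R^3$. Hence light escapes to infinity from every point, and observers at fixed $r$ have infinite proper time. In this sense there is no black hole. We do not discuss geodesics, since $a$ is only known to be measurable in $t$.
\end{remark}

\section{Riemann invariants and entropies}\label{sec:ent}

In this section, $(W,Z)\in\R^2$ serve as coordinates in $\K$, while $\nabla$ and $\p_S$ refer to the variables $U=(E,S)$. Let
$$
u=(\cosh\psi,\sinh\psi),\quad u^\perp=(\sinh\psi,\cosh\psi),\quad e_\pm=u\pm cu^\perp,\quad \lambda_\pm=e_\pm^1/e_\pm^0 .
$$
Then $u\wedge u^\perp=1$, $|\lambda_\pm|<1$ and $2e^0_\pm=(1\pm c)e^\psi+(1\mp c)e^{-\psi}$.

For $|\s|<c$ we put $\kappa=\frac{1-c^2}{4c}$, $\zeta=\frac{c+\s}{c-\s}$ and
$$
\alpha=\frac{1-c\s}{2(c-\s)}=\frac b4+\kappa\zeta,\qquad \beta=\frac{1+c\s}{2(c+\s)}=\frac b4+\frac\kappa\zeta .
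$$
Both numbers exceed $1/2$. We define
$$
f_\s=e^{\alpha W+\beta Z},\qquad J_\s=f_\s\,(u+\s u^\perp),\qquad \eta_\s=J^0_\s,\qquad h_\s=\s\cosh\psi-c^2\sinh\psi .
$$
Clearly, $|J_\s^1|\le\eta_\s$, and $\eta_\s$ is comparable with $f_\s\cosh\psi$. As a function of $U$, the vector $J_\s$ is homogeneous of degree
$$
d=\frac{\alpha+\beta}b=\frac{c^2(1-\s^2)}{(1+c^2)(c^2-\s^2)},
$$
and $d>1$ exactly when $|\s|>c^2$.

Since $\psi=(W-Z)/2$, differentiation gives
\begin{equation}\label{dJ}
\p_WJ_\s=A_\s e_+,\qquad \p_ZJ_\s=\zeta^{-1}A_\s e_-,\qquad A_\s=\frac{1-\s^2}{2(c-\s)}f_\s .
\end{equation}
We also have $J_{\pm c^2}=(E\pm S,\,S\pm P)$. Hence $\p_WU=\frac b2\varrho\, e_+^0e_+$ and $\p_ZU=\frac b2\varrho\, e_-^0e_-$, and these are eigenvectors of $DF$ with the eigenvalues $\lambda_+$ and $\lambda_-$. It follows that
$$
\nabla J^1_\s=\nabla\eta_\s\,DF,\qquad \nabla\Phi_\pm\,DF=\lambda_\pm\nabla\Phi_\pm .
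$$
In other words, each $J_\s$ is an entropy pair. Using $F=DF\,U$, $e_-\wedge e_+=2c$ and $U=\varrho(\cosh\psi\,u+c^2\sinh\psi\,u^\perp)$, we obtain
\begin{gather}
\nabla\Phi_\pm\cdot F=\lambda_\pm\Phi_\pm,\qquad \frac{\p_S\Phi_\pm}{\Phi_\pm}=\pm\frac{e^0_\mp}{c\varrho\, e^0_\pm},\qquad \lambda_\pm E-S=\pm\frac{c\varrho\, e_\mp^0}{e^0_\pm},\label{id1}\\
\nabla\eta_\s\cdot F=\frac{A_\s}b\big(e_+^1+\zeta^{-1}e_-^1\big),\qquad \p_S\eta_\s=\frac{d f_\s h_\s}{c^2\varrho},\qquad U\wedge J_\s=\varrho f_\s h_\s .\label{id2}
\end{gather}

\begin{lemma}\label{convex}
The function $\eta_0$ is concave on $\K$, and $\Phi_\pm$ are convex. For $c^2<|\s|<c$, the function $\eta_\s$ is convex and
\begin{equation}\label{hess}
(\nabla\eta_\s\cdot V)^2\le\frac d{d-1}\,\eta_\s\,\nabla^2\eta_\s(V,V)\qquad\text{for all } V\in\R^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let the indices $i=1,2$ refer to the parameters $c^2$ and $-c^2$, so that $\eta_1=E+S$ and $\eta_2=E-S$. At a given point, write $\nabla\eta_\s=\sum\Lambda_i\nabla\eta_i$ and put $Y_i=\Lambda_iA_i/A_\s$. By \eqref{dJ}, we have $\sum Y_i=1$ and $\sum Y_i/\zeta_i=1/\zeta$.

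In the basis $(\p_WU,\p_ZU)$, the entries of $\nabla^2\eta_\s$ are the second derivatives with respect to $W,Z$ of $\eta_\s-\sum\Lambda_i\eta_i$, with $\Lambda_i$ frozen. The mixed entry is $\kappa A_\s e_+^0(\zeta^{-1}-\sum Y_i\zeta_i^{-1})=0$. The diagonal entries are
\begin{align*}
\kappa A_\s e_+^0\Big(\zeta-\sum Y_i\zeta_i\Big)&=\kappa A_\s e_+^0\,\zeta^{-1}(\zeta-\zeta_1)(\zeta-\zeta_2),\\
\kappa A_\s e_-^0\Big(\zeta^{-2}-\sum Y_i\zeta_i^{-2}\Big)&=\kappa A_\s e_-^0\,(\zeta^{-1}-\zeta_1^{-1})(\zeta^{-1}-\zeta_2^{-1}).
\end{align*}
Both have the sign of $|\s|-c^2$.

For $|\s|>c^2$, the positive function $\eta_\s^{1/d}$ is homogeneous of degree one and has convex sublevel sets. It is therefore convex, which is inequality \eqref{hess}. Finally, $\eta_\s^{1/d}\to\Phi_\pm$ as $\s\to\pm c$.
\end{proof}

\begin{lemma}\label{dom}
Let $|\s|<c$ and $p\ge1$. If $\s'<c$ is sufficiently close to $c$, then
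$$
\frac{\eta_\s^p}{1+\eta_{\s'}}\to0\qquad\text{as } |W|+|Z|\to\infty,\quad Z\le0.
$$
\end{lemma}

\begin{proof}
The function $\eta_\s$ is comparable with $\exp(\alpha W+\beta Z+|W-Z|/2)$. For $W\le0$ this tends to zero, because $\alpha,\beta>1/2$. For $W\ge0$ it equals $\exp((\alpha+\frac12)W+(\beta-\frac12)Z)$. It suffices to choose $\s'$ with $\alpha'+\frac12>p(\alpha+\frac12)$ and $\beta'<\beta$.
\end{proof}

\section{Approximate local-in-time solutions}\label{sec:loc}

To avoid a boundary condition, we move the centre to $-\infty$. For small $\eps>0$, define $r=r(x)>0$ and $\ell=\ell(x)$ on $\R$ by
$$
x=r+\eps\log r,\qquad \ell=r+\eps .
$$
Then $\dd x/\ell=\dd r/r$, $0<\ell_x<1$ and $|\ell_{xx}|\le1/\ell$. For $\nu>0$ we consider the system
\begin{gather}
U_t+(qF(U))_x=\nu U_{xx}+\frac q\ell\,(0,G),\qquad x\in\R,\ t>0,\label{app1}\\
m=\int_{-\infty}^xE\dd x',\qquad \mu=\frac m\ell,\qquad \log q=\int_{-\infty}^x\frac\Gamma\ell\dd x',\label{app2}
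\end{gather}
with $N=\sqrt{1-2\mu}$ and with $\Gamma$, $G$ as in \eqref{GG}.

Let $\phi_\eps\ge0$ be a standard mollifier supported in $[-\eps,\eps]$, and let $w=r^2(1+r)^{-4}$. The initial condition is
$$
U(0,x)=\big(\phi_\eps*(\mathbf 1_{[\eps^{1/2},\,\eps^{-1/2}]}U_0)\big)(x)+(\eps w(x),0).
$$
On the support of the first term, $x/r\to1$ uniformly as $\eps\to0$. The assumptions of Theorem \ref{main} therefore give, with constants independent of $\eps$,
\begin{equation}\label{data}
|\psi(0,x)|\le\|\psi_0\|_\infty,\qquad E(0,x)\le C\min\{1,r^2\},\qquad m(0,\infty)\le M+1 .
\end{equation}
Moreover, $U(0)\to U_0$ in $L^1(\R)$, where $U_0=0$ for $x<0$. By Lemma \ref{convex} and homogeneity,
\begin{equation}\label{data2}
\Phi_-(U(0))\le\phi_\eps*\Phi_-(U_0)+\eps .
\end{equation}

\begin{proposition}\label{local}
For small $\eps$ and each $\nu>0$, problem \eqref{app1}--\eqref{app2} has a classical solution on a maximal interval $[0,T_{\max})$. On compact subintervals, $U/w$ stays in a compact subset of $\K$, $U_x/w$ is bounded, and $\sup\mu<1/2$. If $T_{\max}<\infty$, then one of the functions $E$, $1/N$, $q$ is unbounded.
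\end{proposition}

\begin{proof}
The function $\log w$ is Lipschitz in $x$. Hence, in the norm $\|U/w\|_\infty$, the operators $e^{\nu t\p_x^2}$ and $t^{1/2}\p_xe^{\nu t\p_x^2}$ are bounded for $t\le1$. The functions $F$ and $\varrho$ are smooth and homogeneous of degree one on $\K$, and the integrals in \eqref{app2} converge if $|U|\le Cw$. Thus $qF(U)$ and $qG/\ell$ are Lipschitz functions of $U$ in this norm, as long as $U/w$ remains in a compact subset of $\K$ and $\mu$ remains away from $1/2$. A contraction argument for the Duhamel formula and parabolic regularity give a local classical solution with the stated properties.

Suppose that $E$, $1/N$ and $q$ are bounded on a finite interval $[0,T_{\max})$. We have $|S\pm P|\le E\pm S$ and $E\pm S\ge\frac12(1-c^2)\varrho$. So each of the functions $A=E\pm S$ solves a linear equation
$$
A_t+(v_1A)_x=\nu A_{xx}+v_2A
$$
with bounded coefficients $v_1,v_2$. By Aronson's theorem \cite{Ar}, on a finite time interval the fundamental solution of such an equation lies between two Gaussian kernels. This yields $C^{-1}w\le E\pm S\le Cw$. The Duhamel formula then gives uniform H\"older bounds for $U/w$, and the solution can be continued.
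\end{proof}

Integrating the first equation in \eqref{app1}, we get
\begin{equation}\label{mass}
m_t=\nu m_{xx}-qS,
\end{equation}
and $m(t,\infty)$ is constant. For $\eta=\eta_\s$, the chain rule gives
\begin{equation}\label{entid}
\eta_t+(qJ^1_\s)_x=\nu\eta_{xx}-\nu D_\s+\frac q\ell\,Q_\s,\qquad D_\s=\nabla^2\eta(U_x,U_x),
\end{equation}
where $Q_\s=\Gamma(J_\s^1-\nabla\eta\cdot F)+G\,\p_S\eta$. If $\mu\le\mu_*$, then \eqref{id2} implies
\begin{equation}\label{Q}
|Q_\s-2df_\s h_\s|\le C(\varrho+\mu)\,\eta_\s .
\end{equation}

\section{A priori estimates and continuation in time}

Fix $\delta\in(0,\delta_*)$, $\mu_0\in(\Con(U_0),\mu_*)$ and $\theta\in(\Con(U_0)/\mu_0,1)$. Our barriers are
\begin{equation}\label{B}
B(t,x)=\min\Big\{\mu_0,\ \frac{\mu_*r^\delta}{r^\delta+R(t)^\delta}\Big\},\qquad \M(t,x)=\int_{-\infty}^xB\dd x',
\end{equation}
where $R(t)=R_0+R_1t$. The second expression in $B$ is the smaller one for $r<y_0R$, where $y_0^\delta=\mu_0/(\mu_*-\mu_0)$. In this section, the constants $C$ do not depend on $\eps$, $\nu$ or $R_1$.

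\begin{proposition}\label{barrier}
There are positive numbers $R_0$, $R_1$, $K$, $\eps_0$ with the following property. If $\eps<\eps_0$, $T<\infty$ and $\nu$ is sufficiently small, depending on $\eps$ and $T$, then $T_{\max}>T$, and on $[0,T]\times\R$ we have
\begin{equation}\label{three}
{\rm(i)}\ \ m<\M,\qquad {\rm(ii)}\ \ \Phi_-<\theta BN^b,\qquad {\rm(iii)}\ \ \Phi_+<Ke^{Kt/\eps}N^{-b}.
\end{equation}
Moreover, $\mu<\mu_*$, $\mu\le Cr^\delta$ and $|\log q|\le C$ there.
\end{proposition}

\begin{proof}
\emph{Step 1: the initial time.} If $R_0\le1$, then $B(0,x)\ge\frac12\mu_0r^\delta$ for $r\le1$. By \eqref{data}, inequalities (i) and (ii) hold at $t=0$ for $r\le r_1$, with some $r_1>0$ independent of $R_0$ and $\eps$.

For $r\ge r_1$ and small $R_0$, we have $B=\mu_0$ and $\M\ge\mu_0(r-y_0R_0)$. In this region, $\mu(0)$ converges uniformly to the corresponding function for $U_0$ as $\eps\to0$. Since $\Con(U_0)<\theta\mu_0$, inequality \eqref{data2} shows that (i) and (ii) hold at $t=0$ if first $R_0$ and then $\eps_0\le R_0$ are small. This fixes $R_0$. Inequality (iii) holds at $t=0$ for large $K$, by \eqref{data}.

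\emph{Step 2: properties of the barriers.} For $r\le y_0R$ we have $rB_r=\delta B(1-B/\mu_*)$ and $B_t=-R_1rB_r/R$. For $r\ge y_0R$ the function $B$ is constant. Also, $2bB/(1-2B)\le\delta_*B/\mu_*$. Consequently, on both pieces,
\begin{equation}\label{margin}
\frac{rB_r}B+\frac{2bB}{1-2B}\le\delta_*-\gamma,\qquad \gamma=(\delta_*-\delta)\Big(1-\frac{\mu_0}{\mu_*}\Big)>0 .
\end{equation}
Since $\ell\le(y_0+1)R$ wherever $B_t\ne0$, and $\dd x=\ell\dd r/r$, we also have
\begin{equation}\label{time}
\ell|B_t|\le(y_0+1)R_1B,\qquad |\M_t|\le(y_0+1)R_1B .
\end{equation}
Next, $\int_0^rB\dd r'/r'\le CB(1+r)$, and so $\M\le B\,(r+C\eps(1+r))$. Using $B\le Cr^\delta$ and $\eps r^\delta\le\eps^\delta\ell$, we see that $m\le\M$ implies
\begin{equation}\label{mu}
\mu\le C\min\{r^\delta,r^{-1}\},\qquad \mu\le B+C\eps^\delta<\mu_*
\end{equation}
for small $\eps_0$. An integration by parts gives $\int_{-\infty}^xE/\ell\le\mu(x)+\int_{-\infty}^x\mu/\ell$. Hence $m\le\M$ also implies
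\begin{equation}\label{q}
\int_{-\infty}^x\frac{|\Gamma|}\ell\dd x'\le C\min\{1,r^\delta\}.
\end{equation}
In particular, $q_0\le q\le1/q_0$ for some $q_0>0$ independent of $\eps$, $\nu$ and $R_1$.

\emph{Step 3: the first contact.} By Proposition \ref{local}, in each of the inequalities \eqref{three} the ratio of the left side to the right side tends to zero as $|x|\to\infty$, locally uniformly in time. Suppose that \eqref{three} fails at some time in $[0,T]\cap[0,T_{\max})$. Then there is a first such time $t_0>0$, and equality holds in one of (i)--(iii) at a point $(t_0,x_0)$. Up to time $t_0$, estimates \eqref{mu} and \eqref{q} are valid. By \eqref{EPhi}, we also have $E\le C_{\eps,T}$ with a constant independent of $\nu$. We exclude the three cases in turn.

\emph{Step 4: contact in} (i). At $(t_0,x_0)$ we have $E=B$ and $m_t\ge\M_t$. Since $0\le B_x\le B/\ell$, we also have $m_{xx}\le B/\eps$. Now (ii) and \eqref{EPhi} give
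$$
\varrho\, e^{-b\psi}\le\theta E\le\theta\varrho\, e^{2|\psi|}.
$$
As $b>2$ and $\theta<1$, this forces $\psi\ge\psi_1=|\log\theta|/(b+2)>0$. Thus the fluid moves outward at the point of contact, and $S\ge E\tanh\psi_1$. By \eqref{mass},
$$
m_t\le-\big(q_0\tanh\psi_1-\nu/\eps\big)B .
$$
This contradicts \eqref{time} if $(y_0+1)R_1<\frac12q_0\tanh\psi_1$ and $\nu$ is small.

\emph{Step 5: contact in} (ii) \emph{or} (iii). Write the right side of the inequality as $\chi=\chi_0N^{\mp b}$, where the upper sign refers to $\Phi_+$. In case (ii), we replace $B$ by that one of the two smooth functions in \eqref{B} which equals $B$ at $(t_0,x_0)$. For the operator $\mathcal P=\p_t+q\lambda_\pm\p_x-\nu\p_x^2$, we then have $\mathcal P\chi\le\mathcal P\Phi_\pm$ at the point of contact.

Since $q_x=q\Gamma/\ell$ and $\Phi_\pm$ is convex, \eqref{id1} yields
$$
\frac{\mathcal P\Phi_\pm}{\Phi_\pm}\le\frac q\ell\Big(-\Gamma\lambda_\pm\pm\frac{G\,e^0_\mp}{c\varrho\, e^0_\pm}\Big).
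$$
On the other hand, we regard $\chi$ as a function of $(t,x,m)$ and use \eqref{mass} with $m_x=E$ to obtain
$$
\frac{\mathcal P\chi}\chi=(\p_t+q\lambda_\pm\p_x)\log\chi_0\pm\frac{bq}{\ell N^2}\big(\lambda_\pm E-S-\lambda_\pm\ell_x\mu\big)+O\Big(\frac{\nu(1+E)^2}{\ell^2}\Big).
$$
Using the last identity in \eqref{id1}, we conclude that
\begin{equation}\label{contact}
\ell\,(\p_t+q\lambda_\pm\p_x)\log\chi_0\le q\,\Sigma_\pm+C_{\eps,T}\,\nu,
\end{equation}
where
$$
e_\pm^0\Sigma_\pm=-\Gamma e_\pm^1\pm\frac G{c\varrho}\,e^0_\mp-\frac b{N^2}\big(c\varrho\, e^0_\mp\mp\ell_x\mu\, e^1_\pm\big).
$$
We insert \eqref{GG} and apply the identities
$$
(1-c)e_+^0-(1+c)e_-^1=(1+c)e_-^0-(1-c)e_+^1=(1+c^2)e^{-\psi}.
$$
The result is
\begin{align*}
e_-^0\Sigma_-&=-2ce_+^0-(1-c)(1+c^2)\frac{\varrho\, e^{-\psi}}{N^2}+\frac{b\mu}{N^2}\Big((1+c)e^{-\psi}+(1-\ell_x)e_-^1\Big),\\
e_+^0\Sigma_+&=2ce_-^0-(1+c)(1+c^2)\frac{\varrho\, e^{-\psi}}{N^2}+\frac\mu{N^2}\Big((b\ell_x-2)e_+^1-\frac{1-c^2}c\,e_-^0\Big).
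\end{align*}
Owing to the factor $N^{\mp b}$ in the barrier, the terms containing $\varrho$ are negative. The ratio $e_+^0/e_-^0$ lies between $\frac{1-c}{1+c}$ and $\frac{1+c}{1-c}$, and the last bracket in the first line is at most $2e_-^0$. Therefore
\begin{equation}\label{Sigma}
\Sigma_-\le-\delta_*+\frac{2b\mu}{1-2\mu},\qquad \Sigma_+\le C .
\end{equation}

In case (iii), the left side of \eqref{contact} is at least $K$. This is impossible for large $K$ and small $\nu$. In case (ii), the left side is at least $-(y_0+1)R_1-q\,rB_r/B$, by \eqref{time}. Then \eqref{margin}, \eqref{mu} and \eqref{Sigma} give
$$
q\,(\gamma-C\eps^\delta)\le(y_0+1)R_1+C_{\eps,T}\,\nu .
$$
This is impossible if $(y_0+1)R_1<q_0\gamma/4$ and $\eps_0$, $\nu$ are small.

Thus \eqref{three} persists. The functions $E$, $1/N$ and $q$ stay bounded, and $T_{\max}>T$ by Proposition \ref{local}.
\end{proof}

The bound (iii) degenerates as $\eps\to0$. The following estimate replaces it in the limit. Here we need $\delta$ to be close to $\delta_*$.

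\begin{proposition}\label{moments}
For each $\s\in(c^2,c)$ there is $s>0$ such that
$$
\sup_{0\le t\le T}\int_\R r^{-s}\eta_\s(U)\dd x\le C_{\s,T},
$$
provided $\eps$ is small and $\nu$ is small depending on $\eps$, $\s$ and $T$.
\end{proposition}

\begin{proof}
Since $2(\s-c^2)/(1+\s)<\delta_*$, we can choose $\delta<\delta_*$ and $s$ with
\begin{equation}\label{s}
2d\,\frac{\s-c^2}{1+\s}<s<\delta d .
\end{equation}
We apply Proposition \ref{barrier} with this $\delta$ and omit the index $\s$. Let $\Theta=r^{-s}e^{-\Lambda\mu}$, where $\Lambda$ is a large constant. By \eqref{mass} and \eqref{entid},
$$
\frac{\rm d}{{\rm d}t}\int\Theta\eta\dd x=\int\frac q\ell\,\Theta\,X\dd x+\nu\int\Big(\Lambda E\Big(\frac{\Theta\eta}\ell\Big)_x-\Theta_x\eta_x-\Theta D\Big)\dd x,
$$
where
$$
X=Q-sJ^1-\Lambda\,U\wedge J+\Lambda\ell_x\mu J^1 .
$$
The integrations by parts are justified because $|U|+|U_x|\le C_{\eps,\nu,T}\,w$ and $s<d$. Since $E\le C_{\eps,T}$, the last integrand is at most $C_{\eps,T}\Theta(\eta+|\eta_x|)-\Theta D$. By \eqref{hess}, this is at most $C_{\eps,T}\Theta\eta$. So the viscous term does not exceed $\int\Theta\eta\dd x$ when $\nu$ is small.

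By \eqref{id2}, we have $U\wedge J=\varrho fh\ge\frac12(\s-c^2)\varrho\eta$. For large $\Lambda$, this term absorbs the term $C\varrho\eta$ in \eqref{Q}. Thus
$$
X\le2dfh-sJ^1+C\mu\eta\le\tfrac12f\Big(\big[2d(\s-c^2)-s(1+\s)\big]e^\psi+Ce^{-\psi}\Big)+C\mu\eta .
$$
The square bracket is negative by \eqref{s}. Hence there are $\gamma_1>0$ and $\psi_2$ such that $X\le(C\mu-\gamma_1)\eta$ for $\psi\ge\psi_2$. For $\psi\le\psi_2$ we use $f=\Phi_-^de^{2\alpha\psi}$ and $2\alpha>1$, which give $\eta\le C\Phi_-^d\le C\min\{1,r\}^{\delta d}$. In all cases,
$$
X\le(C\mu-\gamma_1)\eta+C\min\{1,r\}^{\delta d}.
$$
As $\mu\le Cr^\delta$, the quotient $(C\mu-\gamma_1)/\ell$ is bounded above uniformly in $\eps$. Therefore
$$
\frac{\rm d}{{\rm d}t}\int\Theta\eta\dd x\le C\int\Theta\eta\dd x+C\int_0^\infty r^{-s}\min\{1,r\}^{\delta d}\,\frac{\dd r}r .
$$
The last integral is finite by \eqref{s}. At $t=0$ we have $\eta\le CE^d$, so $\int\Theta\eta\dd x\le C$ by \eqref{data}. The Gronwall lemma completes the proof.
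\end{proof}

\section{Passage to the limit}\label{sec:lim}

We first identify the measures which satisfy Tartar's commutation relation.

\begin{lemma}\label{dirac}
Let $\omega$ be a nonnegative measure of mass at most $1$ on the half-plane $\{(W,Z):Z\le0\}$, and write $\la g\ra=\int g\dd\omega$. Assume that $\la\eta_\s^2\ra<\infty$ for all $|\s|<c$, and that
\begin{equation}\label{tartar}
\la J_\s\wedge J_\tau\ra=\la J_\s\ra\wedge\la J_\tau\ra\qquad\text{for all } \s,\tau\in(-c,-c^2).
\end{equation}
Then either $\omega=0$ or $\omega$ is a unit Dirac mass.
\end{lemma}

\begin{proof}
Let $\omega\neq0$, and let $z$ be the supremum of $Z$ on its support.

\emph{Step 1: $Z=z$ almost everywhere.} We use the parameter $\xi=\kappa/\zeta$, which tends to $+\infty$ as $\s\to-c$. Then
$$
f_\s=\varrho^{1/2}e^{\kappa^2W/\xi+\xi Z},\qquad J_\s\wedge J_{\s'}=(\s'-\s)f_\s f_{\s'},\qquad \s'-\s=\frac{2c\kappa(\xi-\xi')}{(\kappa+\xi)(\kappa+\xi')}.
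$$
Define
$$
H(\xi,\xi')=\Big\la\varrho\,\exp\Big(\kappa^2\big(\tfrac1\xi+\tfrac1{\xi'}\big)W+(\xi+\xi')(Z-z)\Big)\Big\ra .
$$
Any four vectors in $\R^2$ satisfy $\sum(V_j\wedge V_l)(V_i\wedge V_4)=0$, where the sum runs over the cyclic permutations $(i,j,l)$ of $(1,2,3)$. We apply this to the vectors $\la J_\s\ra$ with the parameters $n+1$, $n+2$, $n+3$ and $\xi$, where $n$ and $\xi$ are large. We use \eqref{tartar} and cancel a common factor to get
\begin{equation}\label{pl}
\sum(j-l)\,(n+i-\xi)\,H(n+j,n+l)\,H(n+i,\xi)=0 .
\end{equation}

On the half-plane $Z\le0$, we have $\varrho\, e^{|W|/2}\le1$ for $W\le0$, and $\varrho\, e^{|W|/2}\le\varrho\, e^{2\psi}\le4E$ for $W\ge0$. Since $2E=\eta_{c^2}+\eta_{-c^2}$, it follows that $\la\varrho\, e^{|W|/2}\ra<\infty$. Hence, for large $n$, the functions $\xi\mapsto H(n+i,\xi)$ are holomorphic in the connected open set
$$
\{\xi\in\mathbb C:\ \operatorname{Re}\xi>-n-1,\ |\xi|>n/2\}.
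$$
Identity \eqref{pl} extends to this set, and we take $\xi=-n$ in it. By dominated convergence,
\begin{equation}\label{lim1}
H(n+i,-n)\to\la\varrho\, e^{i(Z-z)}\ra\qquad\text{as } n\to\infty,\quad i=1,2,3 .
\end{equation}

We claim that
\begin{equation}\label{lim2}
H(n+j,n+l)/H(n,n)\to1 .
\end{equation}
Let $\mathbb E_n$ be the expectation for the probability measure proportional to $\varrho\, e^{2\kappa^2W/n+2n(Z-z)}\omega$. The ratio in \eqref{lim2} equals $\mathbb E_ne^{\tau_nW+(j+l)(Z-z)}$ with $|\tau_n|\le C/n^2$. By the definition of $z$, we have $H(n,n)\ge e^{-o(n)}$. Consequently, $Z\to z$ in probability and $\mathbb E_ne^{|W|/4}\le e^{o(n)}$. By the Jensen inequality,
$$
\mathbb E_n|e^{\tau_nW}-1|\le\big(\mathbb E_ne^{|W|/4}\big)^{4|\tau_n|}-1\to0 .
$$
Since $e^{(j+l)(Z-z)}\le1$, this proves \eqref{lim2}.

We divide \eqref{pl}, with $\xi=-n$, by $2nH(n,n)$ and let $n\to\infty$. The three coefficients $j-l$ are $-1$, $2$, $-1$, so \eqref{lim1} and \eqref{lim2} give
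$$
\big\la\varrho\, e^{Z-z}(1-e^{Z-z})^2\big\ra=0 .
$$
Thus $Z=z$ almost everywhere.

\emph{Step 2: $W$ is constant.} This is Tartar's argument for scalar equations. On the line $Z=z$, the vectors $J_\s$ tend to $0$ as $W\to-\infty$. We complete $\omega$ to a probability measure $\bar\omega$ on $[-\infty,\infty)$ by placing the missing mass at $-\infty$. Fix $\s<\tau$ in $(-c,-c^2)$. Relation \eqref{tartar} becomes
$$
\iint\big(J_\s(W)-J_\s(W')\big)\wedge\big(J_\tau(W)-J_\tau(W')\big)\dd\bar\omega(W)\dd\bar\omega(W')=0 .
$$
On our line, $e_+(y)\wedge e_+(y')=(1-c^2)\sinh\frac{y'-y}2$. By \eqref{dJ} and symmetrization, for $W'<W$ the integrand is a positive multiple of
$$
\int_{W'}^W\!\!\int_{W'}^W\big(e^{\alpha_\s y+\alpha_\tau y'}-e^{\alpha_\s y'+\alpha_\tau y}\big)\sinh\frac{y'-y}2\dd y\dd y'.
$$
This is positive because $\alpha_\tau>\alpha_\s$. Hence $\bar\omega$ is a Dirac mass, necessarily at a finite point.
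\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The approximate problem does not depend on $\delta$, $\mu_0$, $\s$ or $T$. Take sequences of these parameters with $\delta\to\delta_*$, $\mu_0\to\Con(U_0)$, $\s\to c$ and $T\to\infty$. By a diagonal choice, there are $\eps_k,\nu_k\to0$ such that, for each of these parameter values, the solutions $U^k$ satisfy Propositions \ref{barrier} and \ref{moments} for all large $k$. Note that $r(x)\to x$ and $\ell(x)\to x$ locally uniformly for $x>0$. Local spaces below refer to $t\ge0$ and $x>0$.

\emph{Step 1: compactness of the entropy production.} By \eqref{three}, we have $Z^k\le0$. Lemma \ref{dom} and Proposition \ref{moments} show that every $J_\s(U^k)$ is bounded in every $L^p_{\rm loc}$ with $p<\infty$. The same then holds for $U^k$, $Q_\s$ and $q^k_x$.

Let $\s\in(-c,-c^2)$. Testing \eqref{entid} with a cutoff function, we find that $\nu_kD_\s\ge0$ is bounded in $L^1_{\rm loc}$. By \eqref{hess}, $\nu_k\p_x\eta_\s(U^k)\to0$ in $L^{3/2}_{\rm loc}$. So, in the open quadrant, the divergence of the field $(\eta_\s,q^kJ_\s^1)$ is precompact in $W^{-1,3/2}_{\rm loc}$ and bounded in $W^{-1,4}_{\rm loc}$. By interpolation it is precompact in $H^{-1}_{\rm loc}$, see \cite[Ch.~17]{Da}. The divergence of the field $(0,q^k)$ is also precompact in $H^{-1}_{\rm loc}$.

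\emph{Step 2: strong convergence.} Along a subsequence, $q^k\rightharpoonup\bar q\ge q_0$. Moreover, there are measures $\omega_{t,x}$ of mass at most $1$ on $\{Z\le0\}$ such that
\begin{equation}\label{young}
q^kg(W^k,Z^k)\rightharpoonup\bar q\,\la g\ra
\end{equation}
for all continuous $g$ with compact support. These are the Young measures of $(W^k,Z^k)$ with the weight $q^k$. By Lemma \ref{dom} and Proposition \ref{moments}, relation \eqref{young} extends to all continuous $g$ bounded by finite sums of functions $\eta_\s^p$, and such $g$ are integrable for a.e. $(t,x)$.

We recall the div-curl lemma \cite{Mu,Ta}. If two planar vector fields converge weakly in $L^2_{\rm loc}$ and have divergences precompact in $H^{-1}_{\rm loc}$, then their wedge product converges in distributions to the wedge product of the limits. Applied to $(\eta_\s,q^kJ^1_\s)$ and $(0,q^k)$, it shows that the weak limit of $\eta_\s(U^k)$ is $\la\eta_\s\ra$. Applied to $(\eta_\s,q^kJ^1_\s)$ and $(\eta_\tau,q^kJ^1_\tau)$, it then gives \eqref{tartar} multiplied by $\bar q$. This holds at a.e. point for all rational $\s,\tau\in(-c,-c^2)$, and by continuity for all $\s,\tau$ in that interval.

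By Lemma \ref{dirac}, $\omega_{t,x}$ is either zero or the Dirac mass at a state $U(t,x)\in\K$. In the first case we put $U(t,x)=0$. In both cases $\la U\ra=U$ and $\la|U|^2\ra=|U|^2$, so $q^k|U^k-U|^2\to0$ in $L^1_{\rm loc}$. Along a subsequence, $U^k\to U$ a.e. and in every $L^p_{\rm loc}$ with $p<\infty$.

\emph{Step 3: the equations.} The functions $F$, $\varrho$ and $J_0$ are continuous on $\K\cup\{0\}$ and vanish at $0$. For $J_0$ this follows from $\eta_0\le E^{1/(1+c^2)}$. By \eqref{mu} and \eqref{q}, the region near and to the left of $x=0$ contributes uniformly little to the integrals \eqref{app2}. Hence $m^k$ and $q^k$ converge a.e. to the functions $m$ and $q$ given by \eqref{met}, with $x=r$. We obtain \eqref{weak} for test functions supported in $r>0$.

In the limit, \eqref{three} gives $\mu\le B$ and $\Phi_-\le BN^b$ for every pair $(\delta,\mu_0)$ in our sequence. This proves \eqref{nocol} and \eqref{decay}. Proposition \ref{moments}, Lemma \ref{dom} and the Fatou lemma give $E\in L^\infty((0,T);L^p(0,R))$.

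To admit general test functions in \eqref{weak}, we cut them off on $0<r<r_1$. Since $|S|,P\le E$ and $|\varphi_2|\le Cr$, the terms containing the derivative of the cutoff are bounded by $C\sup_t\big(\mu(t,r_1)+m(t,r_1)\big)$. This tends to zero with $r_1$. The remaining terms converge because $E$ is square integrable up to the centre.

It follows that $m_t=-qS$ and $m_r=E$. Thus $m$ is continuous and $|m_t|\le m_r/q_0$. Hence $m(0,r-t/q_0)\le m(t,r)\le M$ for $r>t/q_0$, and $m(t,\infty)=M$.

\emph{Step 4: the entropy inequality.} For $\s=0$ we have $d=1/(1+c^2)$ and $D_0\le0$. Formulas \eqref{GG} and \eqref{id2} give
$$
Q_0=\Big(\frac{\mu+c^2\varrho}{N^2}-2c^2d\Big)J_0^1,\qquad U\wedge J_0=-c^2\varrho J_0^1 .
$$
Passing to the limit in \eqref{entid}, we get $\p_t\eta_0+\p_r(qJ_0^1)\ge qQ_0/r$. The positive function $\Psi=r^{2c^2d}/N$ belongs to $W^{1,p}_{\rm loc}$ for all finite $p$, so we may multiply this inequality by $\Psi$. From $m_t=-qS$ and $m_r=E$ we obtain
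$$
\eta_0\Psi_t+qJ_0^1\Psi_r=\frac qr\,\Psi\Big(2c^2dJ_0^1+\frac{U\wedge J_0-\mu J_0^1}{N^2}\Big)=-\frac qr\,\Psi Q_0 .
$$
Therefore $\p_t(\Psi\eta_0)+\p_r(\Psi qJ_0^1)\ge0$, which is \eqref{second} up to a positive constant factor.
\end{proof}

\section{Decay of the gravitational field}

\begin{proof}[Proof of Corollary \ref{flat}]
By \eqref{decay} and the conservation of mass,
$$
\mu(t,r)\le C\min\Big\{\Big(\frac r{1+t}\Big)^\delta,\ \frac1r\Big\}.
$$
The two expressions coincide at $r=(1+t)^{\delta/(1+\delta)}$. Splitting the half-line at this radius, we get
$$
\sup_{r>0}\mu(t,r)+\int_0^\infty\mu(t,r)\,\frac{\dd r}r\le C(1+t)^{-\frac\delta{1+\delta}}.
$$
This gives the bound for $N$. Next, $|\Gamma|\le C(\mu+E)$, and an integration by parts shows that $\int_0^\infty E\dd r/r=\int_0^\infty\mu\dd r/r$. By \eqref{met}, $|\log q|$ obeys the same bound, and hence so does $|a-1|=|q/N-1|$.
\end{proof}

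\appendix

\section{Complements on the equations and the singular solution}\label{app}

\subsection{The reduced system}
The $tt$, $tr$ and $rr$ components of the Einstein equations are
$$
m_r=E,\qquad m_t=-qS,\qquad \frac{a_r}a=\frac{\mu+P}{rN^2}.
$$
The first two are equivalent to the first equation in \eqref{eq} together with the first formula in \eqref{met}. They also give
$$
\frac{N_r}N=\frac{\mu-E}{rN^2},\qquad \frac{N_t}N=\frac{qS}{rN^2}.
$$
Since $E-P=(1-c^2)\varrho$, we obtain $rq_r=q\Gamma$. The radial Euler equation reads
$$
\p_t\Big(\frac S{N^2}\Big)+\p_r\Big(\frac{qP}{N^2}\Big)=\frac q{N^2}\Big(\frac{2c^2\varrho}r-E\,\frac{a_r}a-P\,\frac{N_r}N\Big).
$$
Multiplying by $N^2$ and using $EP-S^2=c^2\varrho^2$, we arrive at the second equation in \eqref{eq}. For smooth solutions, the angular Einstein equations then follow from the Bianchi identities. For weak solutions we take the reduced system as the definition; compare \cite{GT,BL}.

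\subsection{The singular steady state}
Let $\psi=0$ and let $\varrho$ be a positive constant. Then $\mu=\varrho$, and \eqref{eq} reduces to $c^2\varrho\,\Gamma=G$. This is the equation $(1+c^2)^2\mu=2c^2(1-2\mu)$, whose root is the number $\mu_s$ in \eqref{sing}. This solution has infinite mass and does not disperse. For each $c$, it shows that a bound on \eqref{conc} by an arbitrary constant cannot by itself imply \eqref{decay}.

\end{document}
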